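\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Law}{\mathrm{Law}}
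\newcommand{\nn}[1]{[\![#1]\!]}

\title{Regularisation by common noise for measure dependent drifts:\\ smoothing and pathwise uniqueness under conditional measure flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a spatially correlated common noise of arbitrarily small intensity restores pathwise uniqueness for McKean--Vlasov equations on the torus whose drift is regular in space but only H\"older continuous in the measure. The dimension and the H\"older exponent are arbitrary. Conditional propagation of chaos follows, with a rate. The proofs rest on a smoothing estimate for the conditional measure flow, which also yields a strong Feller property when an idiosyncratic noise is present.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

Zvonkin \cite{Zvonkin} and Veretennikov \cite{Veretennikov} discovered that an ordinary differential equation with an irregular vector field becomes well posed once a Brownian motion is added to it. This regularisation by noise has since been established for transport equations \cite{FGP}, for random drifts \cite{DR} and for equations in Hilbert spaces \cite{DF}. In the first two settings the It\^o--Wentzell formula is a key tool.

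In a mean-field model with common noise, the state of the system is a conditional law, which is itself a diffusion on the space of probability measures. Its generator is described by the chain rules of \cite{CDLL,CD}, which dos Reis and Platonov \cite{dRP} extended to random fields. These formulae apply to functionals that are already differentiable in the measure. They leave open whether the diffusion \emph{creates} regularity, as Brownian motion does, and so whether Zvonkin's theorem has a counterpart in the measure variable. The test case is the equation
\begin{equation}\label{eq:MV}
\dd X_t=b_t(X_t,\mu_t)\,\dd t+\sqrt{2\nu}\,\dd B_t+\sum_{k}\sigma_k(X_t)\,\dd W^k_t,
\qquad \mu_t=\Law(X_t\mid\cF^0_t),
\end{equation}
on the torus $\bT^d$, with $b$ not Lipschitz in $\mu$. Here $B$ is the idiosyncratic noise, $W=(W^k)_k$ is the common noise and $\cF^0_t$ is the common information.

The idiosyncratic noise compensates for roughness in the space variable \cite{MV,Chaudru,RZ,HSS}. The corresponding uniqueness results retain a Lipschitz or differentiability condition in the measure, for instance with respect to total variation. Without such a condition uniqueness can fail \cite{Scheutzow}, and it can still fail after adding a spatially constant common noise (Remark \ref{rem:Peano}). Regularisation by the latter noise is studied by Cardaliaguet and Jourdain \cite{CJ} in the case of interaction through a conditional expectation. For the spatially correlated noise in \eqref{eq:MV}, propagation of chaos with Lipschitz interactions is due to Coghi and Flandoli \cite{CF}.

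The closest results on a general dependence on the measure are one-dimensional. Marx \cite{Marx1} used an infinite-dimensional common noise to obtain well-posedness in the weak sense, for drifts that may be only measurable in the measure. In \cite{Marx2} he proved a gradient estimate on the circle, with a singularity of order $t^{-(2+\eps)}$. Delarue and Hammersley \cite{DH} constructed a diffusion on the probability measures over $\bR$ whose semigroup maps bounded functions to Lipschitz functions with an integrable singularity, and Delarue and Ouknine \cite{DO} applied it to mean-field games. That construction uses quantile functions, and the lack of a higher-dimensional version is pointed out in \cite{DO}.

\smallskip
\emph{Contribution.} Our main result, Theorem \ref{thm:main}, is a Zvonkin theorem in the measure variable. Let the dimension $d$ and the exponent $\alpha\in(0,1)$ be arbitrary. We take a homogeneous common noise whose Cameron--Martin space is the Sobolev space $H^s$, with $s\ge s_0(d,\alpha)$, and with any positive intensity. If $\mu\mapsto b_t(\cdot,\mu)\in H^s$ is bounded and $\alpha$-H\"older for the Wasserstein distance, then \eqref{eq:MV} has a strong solution and pathwise uniqueness holds. This is proved for every initial law when $\nu=0$, and for every regular positive initial density when $\nu\geq0$. To our knowledge, no pathwise uniqueness theorem for general H\"older functions of the law was known, even for $d=1$.

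Three further results accompany it. The semigroup of the driftless flow maps H\"older functionals to locally Lipschitz ones, with a square integrable singularity in time (Theorem \ref{thm:smoothing}). For $\nu>0$ and a drift that is only measurable in $\mu$, the law of $\mu_t$ is H\"older continuous in total variation as a function of the initial density (Theorem \ref{thm:Feller}). For H\"older drifts, the particle system converges to the strong solution at an algebraic rate (Theorem \ref{thm:chaos}).

\smallskip
\emph{Methodological perspective: from Cameron--Martin shifts to pathwise uniqueness.} The usual way to prove smoothing is to cancel a perturbation of the initial state by a shift of the noise. Here the state is less regular than the Cameron--Martin space, and so is the shift that would be needed. Moreover, when $\nu=0$ there is no dissipation to remove the high frequencies.

We therefore cancel the perturbation only approximately. One shift over a time $\tau$ reduces its low frequencies by a factor $\sqrt\tau$ and loses six derivatives. Repeating this a fixed number of times gives any precision $\eta$ at a cost $\eta^{-\theta}$, where $\theta$ is as small as we like if $s$ is large. A H\"older functional can pay this cost, because its component at scale $\eta$ has size $\eta^\alpha$.

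Cancellation up to a remainder goes back to Hairer and Mattingly \cite{HM}, and was used on the Wasserstein space of the circle in \cite{Marx2}; see also the generalised couplings of \cite{KS}. The removal of the drift by Girsanov's theorem is as in \cite{Marx1}. To pass from smoothing to uniqueness we use L\^e's stochastic sewing argument \cite{Le}, in the spirit of \cite{BDG}. It requires only a first-order estimate, whereas a Zvonkin transform based on the chain rules of \cite{CD,dRP} would require second derivatives in the measure.

\medskip
\textbf{Organisation of the paper.} Section \ref{sec:aux} fixes the model and rewrites the conditional measure flow as a linear equation. Section \ref{sec:smoothing} contains the smoothing estimates. Section \ref{sec:unique} treats pathwise uniqueness and the particle system.

\section{Notation and auxiliary results}\label{sec:aux}

\subsection{Notation and spaces}

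Let $\bT^d=\bR^d/(2\pi\bZ)^d$ carry the normalised Lebesgue measure. The space $\cP$ of probability measures on $\bT^d$ is equipped with the $1$-Wasserstein distance $\cW_1$. We write $\|\cdot\|_j$ for the norm of the Sobolev space $H^j$ of periodic functions, and $\Pi_K$ for the projection on the Fourier modes $|\xi|\le K$. We set
\[
\ell:=\lfloor d/2\rfloor+4,
\]
so that $H^{\ell-1}$ is an algebra embedded in $C^2$.

Fix $T>0$ and $\nu\ge0$. A filtered space $(\Omega^0,(\cF^0_t),\bP^0)$, satisfying the usual conditions, carries independent Brownian motions $(W^k)_{k\ge1}$. Its filtration may be larger than that of $W$. A second space $(\Omega^1,(\cF^1_t),\bP^1)$ carries a $d$-dimensional Brownian motion $B$ and the initial position $X_0\sim\mu_0$. We work on the completed product, with probability $\bP$, and write $\bE^1$ and $\Law^1$ for the expectation and the law over $\Omega^1$.

Constants $C$ and exponents $a\geq1$ may change from line to line. They depend only on $d,\nu,T$, on the noise, on the stated bounds for the drifts and on the order of the moments involved.

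\subsection{The common noise}

\begin{assumption}\label{ass:noise}
The integers $n\ge16$ and $s$ satisfy
\[
s\ge (n+1)(\ell+6n+6)+\ell .
\]
The sequence $(\lambda_\xi)_{\xi\in\bZ^d}$ is even, and $\lambda_\xi(1+|\xi|)^{2s}$ lies between two positive constants. The fields $(\sigma_k)_k$ form an orthonormal basis of $\cH:=H^s(\bT^d;\bR^d)$ for the norm $\|h\|_\cH^2:=\sum_\xi\lambda_\xi^{-1}|\hat h(\xi)|^2$.
\end{assumption}

This assumption is in force throughout. It is unaffected by multiplying $\lambda$ by a positive constant, so the intensity of the noise is arbitrary. We set
\[
J:=s-\ell,\qquad q:=J-6,\qquad Q(x):=\sum_\xi\lambda_\xi e^{i\xi\cdot x},\qquad \kappa:=\nu+\tfrac12Q(0).
\]
Then $\sum_k\sigma_k(x)\otimes\sigma_k(y)=Q(x-y)I_d$. Since $Q$ is even and $J+3<s-d/2$, we have $\cH\subset C^{J+3}$ and
\begin{equation}\label{eq:sigma}
\sum_k\partial_{x_i}\sigma_k\otimes\sigma_k=0,\qquad
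\sup_x\sum_k|D^j\sigma_k(x)|^2<\infty\quad(j\le J+3).
\end{equation}

A \emph{velocity} is a bounded, $(\cF^0_t)$-progressively measurable process $v$ with values in $\cH$. The equation
\begin{equation}\label{eq:SDE}
\dd X_t=v_t(X_t)\,\dd t+\sqrt{2\nu}\,\dd B_t+\sum_k\sigma_k(X_t)\,\dd W^k_t
\end{equation}
generates a flow of diffeomorphisms $x\mapsto X_t(x)$. All moments of $\sup_{t,x}(|DX_t|+|(DX_t)^{-1}|+|D^2X_t|)$ are bounded in terms of the bound on $v$; see \cite[Section 4.6]{Kunita}. We write $\mu^v_t:=\Law^1(X_t(X_0))$. As the coefficients are bounded,
\begin{equation}\label{eq:time}
\bE\big[\cW_1(\mu^v_t,\mu^v_r)^p\big]\le C|t-r|^{p/2},
\end{equation}
uniformly in the initial law.

\begin{definition}
Let $b:[0,T]\times\cP\to\cH$ be bounded and measurable, and write $b_t(x,\mu)=b_t(\mu)(x)$. A \emph{solution} of \eqref{eq:MV} is a continuous $(\cF^0_t)$-adapted process $\mu$ such that $\mu=\mu^v$ for $v_t=b_t(\mu_t)$. It is \emph{strong} if it is adapted to the completed filtration of $W$.
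\end{definition}

Given $\mu$, the process $X$ is the unique strong solution of \eqref{eq:SDE}. Uniqueness of $\mu$ therefore gives uniqueness of $X$.

For a velocity $v$, Girsanov's theorem provides a probability $\tilde\bP=\cE_T\cdot\bP$ under which
\begin{equation}\label{eq:Girsanov}
\tilde W^k_t:=W^k_t+\int_0^t\langle v_r,\sigma_k\rangle_\cH\,\dd r,\qquad k\ge1,
\end{equation}
are independent Brownian motions. Equation \eqref{eq:SDE} has no drift when written in terms of $\tilde W$. All positive and negative moments of the density $\cE_T$ are bounded in terms of the bound on $v$. By Pinsker's inequality,
\begin{equation}\label{eq:Pinsker}
\bE|\cE_t-1|\le\sqrt t\,\sup\|v\|_\cH .
\end{equation}

\subsection{Linear equations with transport noise (classic)}

We treat two cases in parallel. In the first we follow the density of $\mu_t$, and in the second the inverse of the flow.

\begin{assumption}\label{ass:initial}
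One of the following holds.
\begin{itemize}
\item[(D)] $\nu\ge0$ and $\mu_0$ has a strictly positive density in $H^J$.
\item[(F)] $\nu=0$ and $\mu_0\in\cP$ is arbitrary.
\end{itemize}
\end{assumption}

For a vector field $h$ we define
\[
\cT(z)h:=-\mathrm{div}(zh)\ \text{ in case (D)},\qquad \cT(z)h:=-(\nabla z)h\ \text{ in case (F)},
\]
where $z$ is scalar in case (D) and $\bR^d$-valued in case (F). We abbreviate $\sum_k\cT(z)\sigma_k\,\dd W^k$ to $\cT(z)\,\dd W$. By the Leibniz rule and \eqref{eq:sigma}, for $\ell\le j\le J$,
\begin{equation}\label{eq:product}
\|\cT(z)h\|_j\le C\|z\|_{j+1}\|h\|_{j+1},\qquad \sum_k\|\cT(z)\sigma_k\|_j^2\le C\|z\|_{j+1}^2 .
\end{equation}

We use the Krylov--Rozovskii estimate for degenerate parabolic equations in the following form; see \cite{GGK} and \cite{RL}. These references work on $\bR^d$, and their energy estimates apply unchanged on the torus. The parabolicity condition holds because $2\kappa I_d-\sum_k\sigma_k\otimes\sigma_k=2\nu I_d$, and \eqref{eq:sigma} provides the regularity of the coefficients.

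\begin{theorem}\label{thm:linear}
Let $1\le j\le J$, $p\ge2$, and let $v$ be a velocity. Let $z_0$, $f$, $G$ be adapted data for which the right-hand side of \eqref{eq:linear} is finite. Then
\[
\dd z_t=\big(\kappa\Delta z_t+\cT(z_t)v_t+f_t\big)\dd t+\sum_k\big(\cT(z_t)\sigma_k+G^k_t\big)\dd W^k_t
\]
has a unique weakly continuous $H^1$-valued solution. It is weakly continuous in $H^j$, continuous in $H^{j-1}$, and
\begin{equation}\label{eq:linear}
\bE\sup_{t\le T}\|z_t\|_j^p\le C\,\bE\Big[\|z_0\|_j^p+\Big(\int_0^T\Big(\|f_t\|_j^2+\sum_k\|G^k_t\|_{j+1}^2\Big)\dd t\Big)^{p/2}\Big].
\end{equation}
If $\nu>0$ and $f=G=0$, then also $\bE\int_0^T\|z_t\|_{j+1}^2\,\dd t\le C\,\bE\|z_0\|_j^2$.
\end{theorem}

We will apply it to forcing terms that are controlled only after integration in time.

\begin{lemma}\label{lem:forcing}
Let $\ell\le j\le J$, let $\psi$ be a continuous adapted process in $H^{j+2}$ with $\psi_0=0$, and let
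\[
z_t=\int_0^t\big(\kappa\Delta z_r+\cT(z_r)v_r\big)\dd r+\int_0^t\cT(z_r)\,\dd W_r+\psi_t .
\]
Then $\bE\sup_{r\le t}\|z_r\|_j^2\le C\,\bE\sup_{r\le t}\|\psi_r\|_{j+2}^2$ for every $t\le T$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:linear} to $z-\psi$, with $f=\kappa\Delta\psi+\cT(\psi)v$ and $G^k=\cT(\psi)\sigma_k$.
\end{proof}

\subsection{The It\^o--Wentzell representation of the conditional flow}

For $\ell\le j\le J$ we define a set of states $\cO_j$, a map $\pi:\cO_j\to\cP$, a weight $w_j$ and a right inverse $\cR$ of $\cT$.

In case (D), $\cO_j$ is the set of strictly positive probability densities in $H^j$. A \emph{direction} is a function $\delta\in H^j$ with zero mean. We set
\[
\pi(Y):=Y\,\dd x,\qquad w_j(Y):=1+\|Y\|_j+\|1/Y\|_\infty,\qquad \cR(Y)\delta:=-\frac{\nabla\Delta^{-1}\delta}{Y}.
\]

In case (F), $\cO_j$ is the set of maps $Y:\bR^d\to\bR^d$ with $Y-\mathrm{id}\in H^j$ and $\det\nabla Y>0$. Such a map is a proper local diffeomorphism, hence a diffeomorphism of $\bR^d$ and of $\bT^d$. A direction is any $\delta\in H^j$. We write $\|Y\|_j$ for $1+\|Y-\mathrm{id}\|_j$, so that \eqref{eq:product} also holds for $z=Y$, and set
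\[
\pi(Y):=(Y^{-1})_\#\mu_0,\qquad w_j(Y):=1+\|Y\|_j+\|(\nabla Y)^{-1}\|_\infty,\qquad \cR(Y)\delta:=-(\nabla Y)^{-1}\delta .
\]

In both cases $\mu_0=\pi(Y_0)$ for a state $Y_0\in\cO_J$, namely the density of $\mu_0$ or the identity.

\begin{lemma}\label{lem:states}
There is $c_*>0$ such that, for $Y,Y'\in\cO_j$ and every direction $\delta\in H^j$:
\begin{enumerate}[i)]
\item $\cT(Y)\cR(Y)\delta=\delta$ and $\|\cR(Y)\delta\|_{j-1}\le Cw_j(Y)^a\|\delta\|_j$;
\item if $\|\delta\|_j\le c_*/w_j(Y)$, then $Y+\delta\in\cO_j$ and $w_j(Y+\delta)\le2w_j(Y)$;
\item $\cW_1(\pi(Y),\pi(Y'))\le Cw_\ell(Y)\|Y'-Y\|_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the chain rule and the Gagliardo--Nirenberg inequalities, the $H^{j-1}$ norm of $1/Y$, or of $(\nabla Y)^{-1}$, is bounded by a polynomial in $w_j(Y)$. This gives i). Point ii) follows from $H^\ell\subset C^1$ and a Neumann series. Point iii) is clear in case (D). In case (F), put $y=(Y')^{-1}(x)$. Then
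\[
|Y^{-1}(x)-(Y')^{-1}(x)|=|Y^{-1}(Y'(y))-Y^{-1}(Y(y))|\le\|(\nabla Y)^{-1}\|_\infty\|Y'-Y\|_\infty.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:rep}
Let $v$ be a velocity and $Y\in\cO_j$. The equation
\begin{equation}\label{eq:state}
\dd Y_t=\big(\kappa\Delta Y_t+\cT(Y_t)v_t\big)\dd t+\cT(Y_t)\,\dd W_t
\end{equation}
has a unique solution starting from $Y$. It remains in $\cO_j$, the process $\pi(Y_t)$ is the conditional law of \eqref{eq:SDE} started from $\pi(Y)$, and for all $p\geq 2$
\begin{equation}\label{eq:weight}
\bE\sup_{t\le T}w_j(Y_t)^p\le Cw_j(Y)^p .
\end{equation}
\end{lemma}

\begin{proof}
Theorem \ref{thm:linear} gives existence, uniqueness and the moments of $\sup_t\|Y_t\|_j$. In case (F) it is applied to $Y_t-\mathrm{id}$, with $f=-v$ and $G^k=-\sigma_k$.

In case (F), apply the It\^o--Wentzell formula (\cite[Theorem 3.3.1]{Kunita}, see also \cite[Section 2.2]{dRP}) to $Y_t(X_t(x))$. The martingale terms cancel, and so do the terms containing $v$. By \eqref{eq:sigma}, the remaining drift is $(\kappa+\frac12Q(0)-Q(0))\Delta Y_t(X_t(x))=0$. Hence $Y_t=Y\circ X_t^{-1}$. It follows that $\pi(Y_t)=(X_t)_\#\pi(Y)$ and $\|(\nabla Y_t)^{-1}\|_\infty\le\|DX_t\|_\infty\|(\nabla Y)^{-1}\|_\infty$.

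In case (D), the conditional law has the $C^1$ density $\bE^1[(Y/\det DX_t)\circ X_t^{-1}]$. By It\^o's formula this density solves \eqref{eq:state} weakly, so it equals $Y_t$. Jensen's inequality gives $\|1/Y_t\|_\infty\le\|1/Y\|_\infty\,\bE^1\|\det DX_t\|_\infty$.

In both cases \eqref{eq:weight} follows from the moment bounds on the flow.
\end{proof}

We write $S_{r,t}$ for the solution map of \eqref{eq:state} from time $r$ to time $t$ when $v=0$, and $S_t:=S_{0,t}$. The map $S_{r,t}$ is independent of $\cF^0_r$, and $S_{r,t}=S_{u,t}S_{r,u}$ for $r\le u\le t$. The difference of two solutions solves the equation of Theorem \ref{thm:linear} with $f=G=0$. For a bounded measurable $\Phi:\cP\to\bR$ we set
\[
P_t\Phi(Y):=\bE\big[\Phi(\pi(S_tY))\big].
\]

\section{Smoothing along a conditional flow of measures}\label{sec:smoothing}

\subsection{H\"older functionals}

\begin{theorem}\label{thm:smoothing}
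Let $\alpha\in[4/n,1)$. Suppose that $|\Phi|\le1$ and $|\Phi(\mu)-\Phi(\mu')|\le\cW_1(\mu,\mu')^\alpha$. Then, in both cases (D) and (F), for all $r\in(0,1]$ and $Y,Y'\in\cO_q$,
\[
|P_r\Phi(Y')-P_r\Phi(Y)|\le C\,r^{-\frac12+\frac\alpha4}\,w_q(Y)^a\,\|Y'-Y\|_q ,
\]
where $C$ may also depend on $\alpha$.
\end{theorem}

\begin{remark}
Two features matter in Section \ref{sec:unique}. The singularity in $r$ is square integrable, and the weight involves only one of the two states.
\end{remark}

The theorem follows by interpolation from the next estimate, in which the Lipschitz constant of $\Phi$ carries an arbitrarily small factor.

\begin{proposition}\label{prop:key}
Let $\Phi:\cP\to\bR$ be bounded by $A$ and $L$-Lipschitz. For all $r,\eta\in(0,1]$ and $Y,Y'\in\cO_q$,
\[
|P_r\Phi(Y')-P_r\Phi(Y)|\le Cw_q(Y)^a\|Y'-Y\|_q\,\min\Big\{L,\ Ar^{-1/2}\eta^{-2/n}+L\eta\Big\}.
\]
\end{proposition}

\begin{proof}
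Write $\Psi_r:=P_r\Phi$.

\emph{Step 1. The Lipschitz bound.} By Lemma \ref{lem:states} iii), the Cauchy--Schwarz inequality, \eqref{eq:linear} and \eqref{eq:weight},
\begin{equation}\label{eq:Lip}
|\Psi_r(Y')-\Psi_r(Y)|\le CLw_\ell(Y)\|Y'-Y\|_\ell,\qquad Y,Y'\in\cO_\ell .
\end{equation}
This gives the first term in the minimum.

\emph{Step 2. The induction.} For $0\le i\le n$ set $j_i:=q-6(n-i)$. Put $\chi:=s-j_0=\ell+6n+6$ and $\beta:=j_0-\ell$. Assumption \ref{ass:noise} says exactly that $\beta\ge n\chi$. Fix $\tau\in(0,1/n]$ and $K\ge1$, and let
\[
M_i:=A\tau^{-1/2}K^{\chi}+LK^{-\beta}+L\tau^{i/2}.
\]
We claim that, with $C$ and $a$ independent of $\tau$, $K$ and $\Phi$,
\begin{equation}\label{eq:induction}
|\Psi_r(Y')-\Psi_r(Y)|\le CM_i\,w_{j_i}(Y)^a\|Y'-Y\|_{j_i},\qquad r\in[i\tau,1],\quad Y,Y'\in\cO_{j_i}.
\end{equation}
For $i=0$ this follows from \eqref{eq:Lip}. Assume it for some $i<n$. Let $j:=j_{i+1}=j_i+6$ and $r\in[(i+1)\tau,1]$. It suffices to prove that, for every $Y\in\cO_j$ and every direction $\delta\in H^j$,
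\begin{equation}\label{eq:slope}
\limsup_{\eps\downarrow0}\frac{|\Psi_r(Y+\eps\delta)-\Psi_r(Y)|}{\eps}\le CM_{i+1}\,w_j(Y)^a\|\delta\|_j .
\end{equation}
Indeed, suppose first that $\|Y'-Y\|_j\le c_*/w_j(Y)$. The segment from $Y$ to $Y'$ then lies in $\cO_j$ and has weight at most $2w_j(Y)$. The function $\Psi_r$ is continuous along it by \eqref{eq:Lip}, so the bound \eqref{eq:slope} on its Dini derivatives gives \eqref{eq:induction} at level $i+1$. In the opposite case we use $|\Psi_r|\le A\le M_{i+1}$.

In Steps 3 and 4 we fix $Y$ and $\delta$ with $\|\delta\|_j=1$. The symbol $\lesssim$ means an inequality up to a factor $Cw_j(Y)^a$.

\emph{Step 3. Splitting the direction.} Let $g:=\cR(Y)\delta$, $g_K:=\Pi_Kg$ and $\delta_K:=\cT(Y)g_K$. Then $\delta_K$ is a direction and $\delta-\delta_K=\cT(Y)(g-g_K)$. By Lemma \ref{lem:states} i) and \eqref{eq:product},
\begin{equation}\label{eq:split}
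\|g_K\|_{j-1}+\|\delta_K\|_{j-2}\lesssim1,\qquad
\|g_K\|_\cH\lesssim K^{s-j+1}\le K^\chi,\qquad
\|\delta-\delta_K\|_\ell\lesssim K^{-(j-\ell-2)}\le K^{-\beta}.
\end{equation}
Take $\eps$ so small that $Y+\eps\delta$ and $Y+\eps\delta_K$ belong to $\cO_{j-2}$, with $w_{j-2}$ at most $2w_j(Y)$. Then \eqref{eq:Lip} gives
\begin{equation}\label{eq:I}
|\Psi_r(Y+\eps\delta)-\Psi_r(Y+\eps\delta_K)|\lesssim\eps LK^{-\beta}.
\end{equation}

\emph{Step 4. Shifting the noise.} Let $h:=-(\eps/\tau)g_K$, and decrease $\eps$ so that $\|h\|_\cH\le1$. Let $Y^\eps$ solve \eqref{eq:state} on $[0,\tau]$ with the constant velocity $h$, starting from $Y+\eps\delta_K$. Under the change of measure \eqref{eq:Girsanov} it becomes a driftless solution. The Markov property, \eqref{eq:Pinsker} and \eqref{eq:split} therefore give
\begin{equation}\label{eq:II}
\big|\Psi_r(Y+\eps\delta_K)-\bE\Psi_{r-\tau}(Y^\eps_\tau)\big|\le A\sqrt\tau\,\|h\|_\cH\lesssim\eps A\tau^{-1/2}K^\chi .
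\end{equation}

We now compare $Y^\eps_t$ with $Y_t:=S_tY$. Define
\[
z_t:=Y^\eps_t-Y_t-\eps(1-t/\tau)\delta_K ,
\]
so that $z_0=0$ and $z_\tau=Y^\eps_\tau-Y_\tau$. Since $(\eps/\tau)\delta_K=-\cT(Y)h$, the process $z$ satisfies the equation of Lemma \ref{lem:forcing} with velocity $h$ and
\[
\dd\psi_t=\cT(Y_t-Y)h\,\dd t+\eps(1-t/\tau)\Big[\big(\kappa\Delta\delta_K+\cT(\delta_K)h\big)\dd t+\cT(\delta_K)\,\dd W_t\Big].
\]
Equation \eqref{eq:state}, together with \eqref{eq:product} and \eqref{eq:weight}, gives $\bE\sup_{t\le\tau}\|Y_t-Y\|_{j-2}^2\lesssim\tau$. Moreover $\tau\|h\|_{j-1}\lesssim\eps$ by \eqref{eq:split}. Hence the first term of $\psi$ is $\lesssim\eps\sqrt\tau$ in $L^2(\Omega;C([0,\tau];H^{j-4}))$. By \eqref{eq:split} and Doob's inequality, so is the second. Lemma \ref{lem:forcing} yields
\[
\bE\|Y^\eps_\tau-Y_\tau\|_{j_i}^2\lesssim\eps^2\tau .
\]
Both $Y_\tau$ and $Y^\eps_\tau$ lie in $\cO_{j_i}$, and $r-\tau\ge i\tau$. We apply the induction hypothesis with the weight at $Y_\tau$, then the Cauchy--Schwarz inequality and \eqref{eq:weight}:
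\begin{equation}\label{eq:III}
\big|\bE\Psi_{r-\tau}(Y^\eps_\tau)-\Psi_r(Y)\big|\le\bE\big|\Psi_{r-\tau}(Y^\eps_\tau)-\Psi_{r-\tau}(Y_\tau)\big|\lesssim\eps\sqrt\tau\,M_i .
\end{equation}
Since $\sqrt\tau M_i\le M_{i+1}$, the sum of \eqref{eq:I}, \eqref{eq:II} and \eqref{eq:III} gives \eqref{eq:slope}. This proves \eqref{eq:induction} for all $i\le n$.

\emph{Step 5. Choice of the parameters.} Take $\tau:=(r/n)\eta^{2/n}$ and $K:=\eta^{-1/\beta}$. Then $n\tau\le r$, $\tau^{n/2}\le\eta$, $K^{-\beta}=\eta$ and $K^\chi\le\eta^{-1/n}$. Therefore $M_n\le C(Ar^{-1/2}\eta^{-2/n}+L\eta)$. Since $j_n=q$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smoothing}]
For $\eta_i:=2^{-i}$, $i\ge0$, let
\[
\Phi_i(\mu):=\inf_{\mu'\in\cP}\big\{\Phi(\mu')+\eta_i^{\alpha-1}\cW_1(\mu,\mu')\big\},\qquad \Phi_{-1}:=0 .
\]
The function $\Phi_i$ is $\eta_i^{\alpha-1}$-Lipschitz, and $0\le\Phi-\Phi_i\le\eta_i^\alpha$. Thus $\Phi=\sum_{i\ge0}(\Phi_i-\Phi_{i-1})$ uniformly, and the $i$-th term is bounded by $2\eta_i^\alpha$ and is $2\eta_i^{\alpha-1}$-Lipschitz.

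Apply Proposition \ref{prop:key} to this term with $\eta=\eta_i$. Since $2/n\le\alpha/2$, the minimum there is at most
\[
4\min\big\{\eta_i^{\alpha-1},\,r^{-1/2}\eta_i^{\alpha/2}\big\}
\le4\big(\eta_i^{\alpha-1}\big)^{\alpha/2}\big(r^{-1/2}\eta_i^{\alpha/2}\big)^{1-\alpha/2}
=4\,r^{-\frac12+\frac\alpha4}\,\eta_i^{\alpha^2/4}.
\]
This is summable in $i$.
\end{proof}

\subsection{Bounded measurable functionals}

When $\nu>0$, the derivatives lost in Proposition \ref{prop:key} can be recovered by parabolic smoothing, and the cancellation can be repeated indefinitely. Below, $\|\cdot\|_{TV}$ is the supremum of integrals against measurable functions bounded by $1$.

\begin{theorem}\label{thm:Feller}
Let $\nu>0$, and let $b:[0,T]\times\cP\to\cH$ be bounded and measurable. For each initial density in $\cO_J$, equation \eqref{eq:MV} has a solution on some probability space, and the law of the solution is unique. Moreover, there is $c>0$ such that solutions $\mu,\mu'$ started from $Y,Y'\in\cO_J$ satisfy, for $0<t\le1\wedge T$,
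\[
\|\Law(\mu_t)-\Law(\mu'_t)\|_{TV}\le C\big(t^{-1}+w_J(Y)+w_J(Y')\big)\|Y'-Y\|_q^{c}.
\]
\end{theorem}

\begin{proof}
\emph{Step 1. Squaring the distance when $b=0$.} Let $a$ be the exponent in Proposition \ref{prop:key} and put $\theta:=1/(4(a+q+2))$. For $\eps\in(0,1)$, call $Y,Y'\in\cO_J$ \emph{$\eps$-close} if
\[
\|Y'-Y\|_q\le\eps,\qquad w_J(Y)\vee w_J(Y')\le\eps^{-\theta}.
\]
Take such a pair and put $r:=\eps^\theta$. We show that $S_{2r}Y$ and $S_{2r}Y'$ can be coupled so as to be $\eps^2$-close outside an event of probability $C\eps^\theta$.

Let $\eta:=\eps^6$. Up to an additive constant, a function that is $1$-Lipschitz for the distance $1\wedge(\cW_1/\eta)$ is bounded by $1$ and is $\eta^{-1}$-Lipschitz for $\cW_1$. By Proposition \ref{prop:key}, Kantorovich duality and $n\ge16$, there is a coupling $(Z,Z')$ of the laws of $S_rY$ and $S_rY'$ such that
\[
\bP\big(\cW_1(\pi(Z),\pi(Z'))>\eps^6\big)\le C\eps^{1-a\theta}r^{-1/2}\eps^{-12/n}\le C\eps^\theta .
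\]
Continue both states for a further time $r$ with the same independent noise. By \eqref{eq:weight} and Markov's inequality, the weights $w_J$ at times $r$ and $2r$ are at most $\eps^{-2\theta}$ outside an event of probability $C\eps^\theta$.

When $\cW_1(\pi(Z),\pi(Z'))\le\eps^6$ and both weights at time $r$ are at most $\eps^{-2\theta}$, interpolation and $\|\cdot\|_{-\ell}\le C\cW_1$ give
\[
\|Z'-Z\|_1\le C\|Z'-Z\|_{-\ell}^{1/2}\|Z'-Z\|_{\ell+2}^{1/2}\le C\eps^{3-\theta}.
\]
The difference $z$ of the continued states solves the homogeneous linear equation. For such a solution, the two estimates of Theorem \ref{thm:linear} give
\[
\bE\|z_t\|_{j+1}^2\le\frac Ct\,\bE\int_0^t\|z_u\|_{j+1}^2\,\dd u\le\frac Ct\,\bE\|z_0\|_j^2 .
\]
Iterating on $q-1$ subintervals, we get $\bE\|z_r\|_q^2\le Cr^{-q}\|z_0\|_1^2$ for a given $z_0$. Hence, conditionally on $(Z,Z')$ as above, the final difference exceeds $\eps^2$ in $H^q$ with probability at most $C\eps^{1-\theta-q\theta/2}\le C\eps^\theta$. This proves the claim.

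\emph{Step 2. Iteration when $b=0$.} Let $\Phi$ be Lipschitz with $|\Phi|\le1$. Let $o(t,\eps)$ be the supremum of $|P_t\Phi(Y')-P_t\Phi(Y)|$ over $\eps$-close pairs. By Step 1 and the Markov property,
\[
o(t,\eps)\le C\eps^\theta+o(t-2\eps^\theta,\eps^2),\qquad 2\eps^\theta\le t\le1 .
\]
By \eqref{eq:Lip}, $o(t,\eps)\to0$ as $\eps\to0$, uniformly in $t\le1$. If $4\eps^\theta\le t$, the recursion can be iterated indefinitely and gives $o(t,\eps)\le C\eps^\theta$, with $C$ independent of $\Phi$.

Now take $\eps=\|Y'-Y\|_q$. If the pair is not $\eps$-close, or if $4\eps^\theta>t$, the inequality below is trivial. In all cases we obtain
\begin{equation}\label{eq:TV0}
|P_t\Phi(Y')-P_t\Phi(Y)|\le C\big(t^{-1}+w_J(Y)+w_J(Y')\big)\|Y'-Y\|_q^\theta .
\end{equation}
Lipschitz functions determine the total variation norm, so \eqref{eq:TV0} holds for every measurable $\Phi$ with $|\Phi|\le1$.

\emph{Step 3. Adding the drift.} The change of measure \eqref{eq:Girsanov} with $v_t=b_t(\mu_t)$ turns any solution into the driftless flow, and the reverse change of measure constructs a solution. The law of a solution is therefore that of $(\pi(S_tY))_t$, weighted by the stochastic exponential of $\sum_k\int\langle b_t(\pi(S_tY)),\sigma_k\rangle_\cH\,\dd W^k_t$. This gives existence and uniqueness in law.

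Let $|\Phi|\le1$ and $u\le t$. Conditioning at time $u$ in this representation and using \eqref{eq:Pinsker}, we get $|\bE\Phi(\mu_t)-P_u\Phi_{u,t}(Y)|\le C\sqrt u$. Here $\Phi_{u,t}$ is a measurable function bounded by $1$ that does not depend on $Y$. Apply \eqref{eq:TV0} at time $u:=t\wedge\|Y'-Y\|_q^{2\theta/3}$. This proves the theorem with $c=\theta/3$.
\end{proof}

\section{Pathwise uniqueness for measure dependent drifts}\label{sec:unique}

\subsection{The Zvonkin theorem in the measure variable}

\begin{assumption}\label{ass:drift}
The map $b:[0,T]\times\cP\to\cH$ is measurable. There are $M>0$ and $\alpha\in[4/n,1)$ such that, for all $t,\mu,\mu'$,
\[
\|b_t(\mu)\|_\cH\le M,\qquad \|b_t(\mu)-b_t(\mu')\|_\cH\le M\,\cW_1(\mu,\mu')^\alpha .
\]
\end{assumption}

The integer $n$ in Assumption \ref{ass:noise} is arbitrary, so every H\"older exponent is covered by a sufficiently regular noise. From now on constants may depend on $M$ and $\alpha$.

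\begin{theorem}\label{thm:main}
Under Assumptions \ref{ass:noise}, \ref{ass:initial} and \ref{ass:drift}, equation \eqref{eq:MV} has a strong solution. Any two solutions on the same filtered space, with the same $W$ and the same $\mu_0$, are indistinguishable.
\end{theorem}

\begin{remark}[The role of the spatial correlation]\label{rem:Peano}
Let $d=1$, $\nu\ge0$, and consider the sublinear Kuramoto drift
\[
b(x,\mu)=|Z|^{\alpha-1}\,\mathrm{Im}(Ze^{-ix}),\qquad Z=\int e^{iy}\mu(\dd y),
\]
with $b=0$ when $Z=0$. It satisfies Assumption \ref{ass:drift} for every $s$. Without common noise, the uniform law is a stationary solution. Start instead from the density $1+\eps\cos x$. The solution is even, $Z_t$ is positive for small times, and
\[
\dot Z_t=-\nu Z_t+Z_t^\alpha\int\sin^2x\,\mu_t(\dd x).
\]
The last integral is at least $1/4$ on a time interval independent of $\eps$. Hence $Z_t\ge ct^{1/(1-\alpha)}$ for small $t$, uniformly in $\eps$. Letting $\eps\to0$ along a subsequence gives a second solution starting from the uniform law.

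The drift commutes with translations, so a spatially constant common noise merely translates both solutions. Thus even uniqueness in law fails under idiosyncratic and additive common noise of any intensity, while Theorem \ref{thm:main} applies.
\end{remark}

\begin{remark}[Scope]
We have not optimised the lower bound on $s$, which is of order $d/\alpha+1/\alpha^2$. Our argument does not decide pathwise uniqueness for drifts that are only measurable in $\mu$, nor for singular initial laws when $\nu>0$.
\end{remark}

Both parts of Theorem \ref{thm:main} follow from a stability estimate for approximate solutions. For a velocity $v$, define its \emph{defect} by
\[
\mathrm{def}(v):=\bE\Big[\Big(\int_0^T\|v_t-b_t(\mu^v_t)\|_\cH^2\,\dd t\Big)^2\Big]^{1/4}.
\]

\begin{theorem}\label{thm:stability}
Under the assumptions of Theorem \ref{thm:main}, for every $\eps>0$ there is a constant $C_\eps$, independent of the probability space, such that any two velocities $v,v'$ bounded by $M$ satisfy
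\[
\bP\Big(\sup_{t\le T}\cW_1(\mu^v_t,\mu^{v'}_t)>C_\eps\big(\mathrm{def}(v)+\mathrm{def}(v')\big)\Big)\le\eps .
\]
\end{theorem}

\begin{proof}
Put $\gamma:=\frac12+\frac\alpha4\in(\frac12,1)$. Let $Y$ and $Y'$ solve \eqref{eq:state} from $Y_0$, with velocities $v$ and $v'$. Then $\mu^v=\pi(Y)$ and $\mu^{v'}=\pi(Y')$.

\emph{Step 1. Change of measure and localisation.} Apply \eqref{eq:Girsanov} to $v$. Until Step 5 we work under $\tilde\bP$, the maps $S_{r,t}$ are driven by $\tilde W$, and $\nn{\cdot}$ denotes the norm of $L^2(\tilde\bP)$ or of $L^2(\tilde\bP;\cH)$. Then $Y_t=S_tY_0$, while $Y'$ has velocity $v'-v$.

The process $Y'$ is continuous in $H^{J-1}=H^{q+5}$. Fix $R>w_{q+5}(Y_0)$ and set
\[
\vartheta:=\inf\{t\le T:w_{q+5}(Y'_t)\ge R\},\qquad\inf\emptyset:=\infty .
\]
In Steps 2--4, constants may depend on $R$. Let $\bar Y$ solve \eqref{eq:state} from $Y_0$, with noise $\tilde W$ and velocity $\bar v_t:=\mathbf 1_{\{t<\vartheta\}}(v'_t-v_t)$. Thus $\bar Y=Y'$ up to time $\vartheta$. For $r\le t$ define
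\[
D_{r,t}:=\int_r^t\bar v_u\,\dd u,\qquad
\Gamma_{r,t}:=\int_r^t\big(b_u(\pi(\bar Y_u))-b_u(\pi(Y_u))\big)\dd u,\qquad
\mathsf d(r,t):=\nn{\,\sup_{u\in[r,t]}\|D_{r,u}\|_\cH}.
\]
Let $e_t:=(v'_t-b_t(\mu^{v'}_t))-(v_t-b_t(\mu^v_t))$ and $\mathsf e^2:=\tilde\bE\int_0^T\|e_t\|_\cH^2\,\dd t$. By the moment bounds on the Girsanov density,
\begin{equation}\label{eq:e}
\mathsf e\le C\big(\mathrm{def}(v)+\mathrm{def}(v')\big).
\end{equation}

For an interval $I$ let $[\Gamma]_I$ be the supremum of $\nn{\Gamma_{r,t}}/(t-r)^\gamma$ over $r<t$ in $I$. It is finite because $b$ is bounded. With $\vartheta_t:=(\vartheta\vee r)\wedge t$ we have $D_{r,t}=\Gamma_{r,\vartheta_t}+\int_r^{\vartheta_t}e_u\,\dd u$. Since $\gamma>1/2$, Kolmogorov's chaining argument applies to $\Gamma$ in $L^2$ and gives
\begin{equation}\label{eq:chain}
\mathsf d(r,t)\le C(t-r)^\gamma[\Gamma]_{[r,t]}+(t-r)^{1/2}\,\mathsf e .
\end{equation}

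\emph{Step 2. The state is controlled by the integrated velocity.} For $r\le t$ let $\zeta^r_t:=\bar Y_t-S_{r,t}\bar Y_r$. In particular $\zeta^0=\bar Y-Y$. With $a$ the exponent in Theorem \ref{thm:smoothing}, we claim that
\begin{equation}\label{eq:zeta}
\nn{\,\sup_{u\in[r,t]}\|\zeta^r_u\|_q}+\nn{\,w_q(\bar Y_t)^a\|\zeta^r_t\|_q}\le C\,\mathsf d(r,t).
\end{equation}
On $\{\vartheta\le r\}$ we have $\zeta^r=0$, so we work on $\{\vartheta>r\}$. From time $r$, the process $\zeta^r$ satisfies the equation of Lemma \ref{lem:forcing} with zero velocity and $\psi_t=\int_r^t\cT(\bar Y_u)\bar v_u\,\dd u$. As $D$ has finite variation, integration by parts gives
\[
\psi_t=\cT(\bar Y_{\vartheta_t})D_{r,t}-\int_r^{\vartheta_t}\cT(\dd\bar Y_u)D_{r,u}.
\]
Up to time $\vartheta$ we have $\|\bar Y\|_{q+5}\le R$. Hence $\bar Y$ is an It\^o process in $H^{q+3}$ with bounded drift and bounded Hilbert--Schmidt diffusion coefficient. By \eqref{eq:product} and Doob's inequality, $\nn{\,\sup_{u\in[r,t]}\|\psi_u\|_{q+2}}\le C\,\mathsf d(r,t)$. Lemma \ref{lem:forcing} then bounds the first term in \eqref{eq:zeta}.

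Between times $\vartheta_t$ and $t$, both $\bar Y$ and $\zeta^r$ evolve without drift or forcing, and $w_q(\bar Y_{\vartheta_t})\le R$. Condition on $\cF^0_{\vartheta_t}$ and use the strong Markov property of $\tilde W$. The Cauchy--Schwarz inequality, \eqref{eq:weight} and \eqref{eq:linear} with $p=4$ give
\[
\tilde\bE\big[w_q(\bar Y_t)^{2a}\|\zeta^r_t\|_q^2\,\big|\,\cF^0_{\vartheta_t}\big]\le C\|\zeta^r_{\vartheta_t}\|_q^2 .
\]
This bounds the second term in \eqref{eq:zeta}.

\emph{Step 3. Averaging the drift.} For $Z\in\cO_q$ and $0\le t-r\le1$ let
\[
F_{r,t}(Z):=\int_r^t\tilde\bE\big[b_u(\pi(S_{r,u}Z))\big]\dd u\in\cH .
\]
Apply Theorem \ref{thm:smoothing} to $\langle b_u(\cdot),h\rangle_\cH/M$ for each unit vector $h\in\cH$, and integrate in $u$. This gives
\begin{equation}\label{eq:F}
\|F_{r,t}(Z')-F_{r,t}(Z)\|_\cH\le C(t-r)^\gamma w_q(Z)^a\|Z'-Z\|_q .
\end{equation}
Set $A_{r,t}:=F_{r,t}(\bar Y_r)-F_{r,t}(Y_r)$. For $r\le u\le t$ set $\delta A_{r,u,t}:=A_{r,t}-A_{r,u}-A_{u,t}$. By \eqref{eq:F} with $Z=\bar Y_r$ and by \eqref{eq:zeta},
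\begin{equation}\label{eq:A1}
\nn{A_{r,t}}\le C(t-r)^\gamma\,\mathsf d(0,r),\qquad\text{hence}\qquad \nn{\delta A_{r,u,t}}\le C(t-r)^\gamma\,\mathsf d(0,t).
\end{equation}
The Markov property gives $F_{r,t}(Z)=F_{r,u}(Z)+\tilde\bE F_{u,t}(S_{r,u}Z)$. Since $Y_u=S_{r,u}Y_r$, the terms involving $Y$ disappear after conditioning:
\[
\tilde\bE\big[\delta A_{r,u,t}\,\big|\,\cF^0_r\big]=\tilde\bE\big[F_{u,t}(S_{r,u}\bar Y_r)-F_{u,t}(\bar Y_u)\,\big|\,\cF^0_r\big].
\]
By \eqref{eq:F} with $Z=\bar Y_u$ and by \eqref{eq:zeta},
\begin{equation}\label{eq:A2}
\nn{\,\tilde\bE[\delta A_{r,u,t}\,|\,\cF^0_r]}\le C(t-r)^\gamma\,\mathsf d(r,u).
\end{equation}
Finally, \eqref{eq:time} and the H\"older continuity of $b$ give
\begin{equation}\label{eq:A3}
\nn{\Gamma_{r,t}-A_{r,t}}\le C(t-r)^{1+\alpha/2}.
\end{equation}

\emph{Step 4. Sewing.} Let $I=[r,t]$ have length $|I|\le1$. Divide it into $2^i$ intervals $[r_m,t_m]$ of length $\varrho_i:=2^{-i}|I|$, with midpoints $u_m$, and put $\Sigma_i:=\sum_mA_{r_m,t_m}$. Then $\Sigma_0=A_{r,t}$, and $\Sigma_i\to\Gamma_{r,t}$ in $L^2$ by \eqref{eq:A3}. Moreover
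\[
\Sigma_i-\Sigma_{i+1}=\sum_m\delta A_{r_m,u_m,t_m}.
\]
The $m$-th term is $\cF^0_{u_m}$-measurable. After subtracting their conditional expectations given $\cF^0_{r_m}$, the terms are therefore orthogonal in $L^2(\tilde\bP;\cH)$. Using \eqref{eq:A1} for the orthogonal part, and \eqref{eq:A2} and \eqref{eq:chain} for the conditional expectations, we obtain
\[
\nn{\Sigma_i-\Sigma_{i+1}}\le C\,2^{i/2}\varrho_i^\gamma\,\mathsf d(0,t)+C\,2^i\varrho_i^\gamma\big(\varrho_i^\gamma[\Gamma]_I+\varrho_i^{1/2}\mathsf e\big).
\]
Since $\gamma>1/2$, this is summable in $i$. Hence
\[
\nn{\Gamma_{r,t}}\le C|I|^\gamma\big(\mathsf d(0,t)+|I|^\gamma[\Gamma]_I+\mathsf e\big).
\]

Let $I_0=[t_0,t_1]$ have length at most $1$. Apply the last bound to all subintervals of $I_0$. Using $\mathsf d(0,t_1)\le\mathsf d(0,t_0)+\mathsf d(t_0,t_1)$ and \eqref{eq:chain}, we get
\[
[\Gamma]_{I_0}\le C\big(\mathsf d(0,t_0)+\mathsf e\big)+C|I_0|^\gamma[\Gamma]_{I_0}.
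\]
If $|I_0|$ is below a threshold that does not depend on $v$, $v'$ or $t_0$, the last term can be absorbed on the left. Then \eqref{eq:chain} gives $\mathsf d(0,t_1)\le C(\mathsf d(0,t_0)+\mathsf e)$. Starting from $\mathsf d(0,0)=0$, finitely many such steps yield $\mathsf d(0,T)\le C\,\mathsf e$.

\emph{Step 5. Conclusion.} By \eqref{eq:weight} under $\bP$, we can choose $R$, independently of $v'$, so that $\bP(\vartheta\le T)\le\eps/2$. On $\{\vartheta>T\}$ we have $\bar Y=Y'$, and Lemma \ref{lem:states} iii) gives $\cW_1(\mu^v_t,\mu^{v'}_t)\le CR\|\zeta^0_t\|_q$. By \eqref{eq:zeta} and Step 4,
\[
\tilde\bE\Big[\mathbf 1_{\{\vartheta>T\}}\sup_{t\le T}\cW_1(\mu^v_t,\mu^{v'}_t)^2\Big]\le C_R\,\mathsf e^2 .
\]
Every event $E$ satisfies $\bP(E)\le C\,\tilde\bP(E)^{1/2}$. Chebyshev's inequality and \eqref{eq:e} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
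The velocities of two solutions have zero defect. By Theorem \ref{thm:stability} the solutions differ with probability at most $\eps$, for every $\eps>0$. This proves uniqueness.

For existence, define $v^m$ successively on intervals of length $1/m$ by
\[
v^m_t:=b_t\big(\mu^{v^m}_{(t-1/m)^+}\big).
\]
These velocities are adapted to the filtration of $W$ and bounded by $M$. By \eqref{eq:time}, $\mathrm{def}(v^m)\le Cm^{-\alpha/2}$. Theorem \ref{thm:stability} shows that $(\mu^{v^m})_m$ is Cauchy in probability in $C([0,T];\cP)$. Its limit $\mu$ is adapted to the filtration of $W$.

Set $v_t:=b_t(\mu_t)$. Then $v^m\to v$ in $L^2([0,T]\times\Omega;\cH)$ by dominated convergence. The coefficients of \eqref{eq:SDE} are uniformly Lipschitz in space, so Gronwall's lemma gives $\bE\,\cW_1(\mu^{v^m}_t,\mu^v_t)\to0$ for each $t$. Hence $\mu=\mu^v$.
\end{proof}

\subsection{The particle system}

Suppose now that $\Omega^0$ also carries $d$-dimensional Brownian motions $B^1,\dots,B^N$, independent of one another and of $W$, and $\cF^0_0$-measurable i.i.d.\ positions $X^i_0\sim\mu_0$. Consider an adapted solution of
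\begin{equation}\label{eq:particles}
\dd X^i_t=b_t(X^i_t,\bar\mu^N_t)\,\dd t+\sqrt{2\nu}\,\dd B^i_t+\sum_k\sigma_k(X^i_t)\,\dd W^k_t,\qquad
\bar\mu^N_t:=\frac1N\sum_{i=1}^N\delta_{X^i_t}.
\end{equation}
Such a solution exists on some probability space, by Girsanov's theorem. Let $r_N:=N^{-1/2}$ if $d=1$, $r_N:=N^{-1/2}\log(1+N)$ if $d=2$, and $r_N:=N^{-1/d}$ if $d\ge3$.

\begin{theorem}\label{thm:chaos}
Under the assumptions of Theorem \ref{thm:main}, let $\mu$ be the strong solution of \eqref{eq:MV} driven by the same $W$ as \eqref{eq:particles}. For every $\eps>0$ there is $C_\eps$ such that, for all $N\geq1$ and $t\le T$,
\[
\bP\big(\cW_1(\bar\mu^N_t,\mu_t)>C_\eps\,r_N^\alpha\big)\le\eps .
\]
\end{theorem}

\begin{proof}
The process $v_t:=b_t(\bar\mu^N_t)$ is a velocity bounded by $M$. Apply \eqref{eq:Girsanov} to it. Under $\tilde\bP$, the processes $\tilde W,B^1,\dots,B^N$ are independent Brownian motions, independent of the initial positions. Each $X^i$ solves the driftless equation driven by $(\tilde W,B^i)$, and $\mu^v$ is the driftless conditional flow driven by $\tilde W$. Given $\tilde W$, the variables $X^i_t$ are therefore i.i.d.\ with law $\mu^v_t$.

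For any law on $\bT^d$, the mean $\cW_1$-distance to the empirical measure of $N$ independent samples is at most $Cr_N$ \cite[Theorem 1]{FG}. Changing one sample changes this distance by at most $C/N$. McDiarmid's inequality then gives $\tilde\bE\,\cW_1(\bar\mu^N_t,\mu^v_t)^p\le Cr_N^p$ for every $p$. By the Cauchy--Schwarz inequality the same bound holds under $\bP$.

Consequently $\mathrm{def}(v)\le Cr_N^\alpha$. We conclude with Theorem \ref{thm:stability}, applied to $v$ and $v'_t=b_t(\mu_t)$, and the triangle inequality.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BDG} O. Butkovsky, K. Dareiotis and M. Gerencs\'er, Approximation of SDEs: a stochastic sewing approach, \emph{Probab. Theory Related Fields} 181 (2021).

\bibitem{CDLL} P. Cardaliaguet, F. Delarue, J.-M. Lasry and P.-L. Lions, \emph{The Master Equation and the Convergence Problem in Mean Field Games}, Princeton University Press, 2019.

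\bibitem{CJ} P. Cardaliaguet and B. Jourdain, Regularization of a mean-field SDE by an additive common noise: the conditional expectation case, arXiv:2605.11785 (2026).

\bibitem{CD} R. Carmona and F. Delarue, \emph{Probabilistic Theory of Mean Field Games with Applications II}, Springer, 2018.

\bibitem{Chaudru} P.-E. Chaudru de Raynal, Strong well posedness of McKean--Vlasov stochastic differential equations with H\"older drift, \emph{Stochastic Process. Appl.} 130 (2020).

\bibitem{CF} M. Coghi and F. Flandoli, Propagation of chaos for interacting particles subject to environmental noise, \emph{Ann. Appl. Probab.} 26 (2016).

\bibitem{DF} G. Da Prato and F. Flandoli, Pathwise uniqueness for a class of SDE in Hilbert spaces and applications, \emph{J. Funct. Anal.} 259 (2010).

\bibitem{DH} F. Delarue and W. R. P. Hammersley, Rearranged stochastic heat equation, \emph{Probab. Theory Related Fields} 191 (2025).

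\bibitem{DO} F. Delarue and Y. Ouknine, Intrinsic regularization by noise for $1d$ mean field games, arXiv:2401.13844 (2024).

\bibitem{dRP} G. dos Reis and V. Platonov, It\^o-Wentzell-Lions formula for measure dependent random fields under full and conditional measure flows, \emph{Potential Anal.} 59 (2023).

\bibitem{DR} R. Duboscq and A. R\'eveillac, Stochastic regularization effects of semi-martingales on random functions, \emph{J. Math. Pures Appl.} 106 (2016).

\bibitem{FGP} F. Flandoli, M. Gubinelli and E. Priola, Well-posedness of the transport equation by stochastic perturbation, \emph{Invent. Math.} 180 (2010).

\bibitem{FG} N. Fournier and A. Guillin, On the rate of convergence in Wasserstein distance of the empirical measure, \emph{Probab. Theory Related Fields} 162 (2015).

\bibitem{GGK} M. Gerencs\'er, I. Gy\"ongy and N. Krylov, On the solvability of degenerate stochastic partial differential equations in Sobolev spaces, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 3 (2015).

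\bibitem{HM} M. Hairer and J. C. Mattingly, Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing, \emph{Ann. of Math.} 164 (2006).

\bibitem{HSS} W. R. P. Hammersley, D. \v Si\v ska and \L. Szpruch, Weak existence and uniqueness for McKean--Vlasov SDEs with common noise, \emph{Ann. Probab.} 49 (2021).

\bibitem{KS} A. Kulik and M. Scheutzow, Well-posedness, stability and sensitivities for stochastic delay equations: a generalized coupling approach, \emph{Ann. Probab.} 48 (2020).

\bibitem{Kunita} H. Kunita, \emph{Stochastic Flows and Stochastic Differential Equations}, Cambridge University Press, 1990.

\bibitem{Le} K. L\^e, A stochastic sewing lemma and applications, \emph{Electron. J. Probab.} 25 (2020).

\bibitem{Marx1} V. Marx, Infinite-dimensional regularization of McKean--Vlasov equation with a Wasserstein diffusion, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57 (2021).

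\bibitem{Marx2} V. Marx, A Bismut--Elworthy inequality for a Wasserstein diffusion on the circle, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 10 (2022).

\bibitem{MV} Yu. Mishura and A. Veretennikov, Existence and uniqueness theorems for solutions of McKean--Vlasov stochastic equations, \emph{Theory Probab. Math. Statist.} 103 (2020).

\bibitem{RZ} M. R\"ockner and X. Zhang, Well-posedness of distribution dependent SDEs with singular drifts, \emph{Bernoulli} 27 (2021).

\bibitem{RL} B. L. Rozovsky and S. V. Lototsky, \emph{Stochastic Evolution Systems}, 2nd ed., Springer, 2018.

\bibitem{Scheutzow} M. Scheutzow, Uniqueness and non-uniqueness of solutions of Vlasov--McKean equations, \emph{J. Austral. Math. Soc. Ser. A} 43 (1987).

\bibitem{Veretennikov} A. Yu. Veretennikov, On strong solutions and explicit formulas for solutions of stochastic integral equations, \emph{Math. USSR-Sb.} 39 (1981).

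\bibitem{Zvonkin} A. K. Zvonkin, A transformation of the phase space of a diffusion process that removes the drift, \emph{Math. USSR-Sb.} 22 (1974).

\end{thebibliography}

\end{document}
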